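# Conley's converse problem: when can an isolated invariant set be continued away?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Conley asked in 1978 to what extent the homotopy index of an isolated invariant set determines its continuation class. For smooth flows in dimension at least 5 we give necessary and sufficient conditions for an isolated invariant set to continue to the empty set. There are exactly three obstructions: homology, Whitehead torsion, and a new nonabelian invariant. In every dimension at least 3, the new obstruction can be nonzero although the forward and backward Conley indices are both trivial. In contrast, for flows on $\mathbb R^n$ with $n\ge4$, the index is trivial if and only if the set continues to the empty set after one contracting variable is added. After $n+4$ such variables are added, the simple homotopy type of the index classifies all continuation classes.

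## 1. Introduction

Let $M$ be a connected smooth $n$-manifold without boundary, and let $X$ be a smooth vector field on it. For compact $K\subset M$, let $\operatorname{Inv}K$ be the union of the complete orbits in $K$. A set $S$ is an *isolated invariant set* if $S=\operatorname{Inv}K\subset\operatorname{int}K$ for some $K$.

Take a smooth family $X_\lambda$ and an isolated invariant set of the field $(X_\lambda,0)$ on $M\times[0,1]$. Its slices $S_\lambda$ are *related by continuation*. We use this term for the equivalence relation so generated. Arbitrary bifurcations are allowed, and the isolating neighbourhood may change.

The *Conley index* $h(S)$ is the pointed homotopy type of $N/N^-$, where $N$ is an isolating block with exit set $N^-$ and entrance set $N^+$. The *backward index* is the type of $N/N^+$. Both are continuation invariants.

The lattice theory of Kalies, Mischaikow and Vandervorst [KMV] aims at a robust, computable description of global dynamics. It lifts a finite lattice of attractors to a lattice of neighbourhoods, and so supplies an index for each Morse set. A nontrivial index certifies that the Morse set survives every continuation. The converse is a question of Conley [C, p. 83]:

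> To what extent does the homotopy index itself determine the equivalence class of isolated invariant sets which are related by continuation?

### Previous results

Reineck [R1] proved that isolated invariant sets of smooth flows continue to those of gradient flows. Under simple-connectivity and dimension hypotheses he reached the minimal number of critical points [R2]. Mrozek, Reineck and Srzednicki [MRS] refined the index using a map from phase space to a base space. Their refinement adds nothing when the phase space is contractible. Jongeneel and Schwan [JS], Jongeneel [J] and Kvalheim [Kv] gave partial answers for asymptotically stable equilibria.

If the block and the behaviour of the flow on its boundary are held fixed, removing $S$ is the subject of the s-cobordism theorem. In Conley's problem the block may change, and even its fundamental group is not invariant. To my knowledge, no general necessary and sufficient condition was known, even for continuation to the empty set.

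### New results

Put $\pi=\pi_1M$. When $H_*(N,N^-;\mathbb Z\pi)=0$, the corresponding based chain complex has a torsion $\tau(S)\in\operatorname{Wh}(\pi)$. In Section 3 we define the *colourings* of $S$. They are pairs of flat bundles on the block and its exterior, whose structure group has a triangular decomposition.

**Theorem A.** *Let $M$ be the interior of a compact manifold, for example a closed manifold or $\mathbb R^n$, with $n\ge5$. An isolated invariant set $S\subset M$ continues to the empty set if and only if*

1. *$H_*(N,N^-;\mathbb Z\pi)=0$,*
2. *$\tau(S)=0$, and*
3. *every colouring of $S$ is trivial.*

Corollary 9 gives a similar criterion for continuation to a hyperbolic equilibrium.

**Theorem B.** *Every manifold of dimension $n\ge3$ carries a vector field with an isolated invariant set that has trivial forward and backward Conley indices and satisfies (1) and (2), but does not continue to the empty set. On $\mathbb R^n$ the field can be taken polynomial.*

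For $S\subset\mathbb R^n$, let $S^{(k)}=S\times\{0\}\subset\mathbb R^{n+k}$. This is an isolated invariant set of $\dot x=X(x)$, $\dot y=-y$, with the same index as $S$.

**Theorem C.** *Let $S\subset\mathbb R^n$, $k\ge1$ and $n+k\ge5$. Then $h(S)$ is trivial if and only if $S^{(k)}$ continues to the empty set.*

Thus for $n\ge4$ one extra variable suffices, and by Theorem B it cannot be omitted.

**Theorem D.** *Let $S_0,S_1\subset\mathbb R^n$ have blocks $N_0,N_1$, and let $k\ge n+4$. Then $S_0^{(k)}$ and $S_1^{(k)}$ are related by continuation if and only if there is a pointed simple homotopy equivalence $N_0/N_0^-\to N_1/N_1^-$.*

We do not decide whether conditions (1)–(3) suffice in dimensions 3 and 4. We also do not classify all continuation classes without stabilization.

### Tools

We use general position, isotopy extension, van Kampen's theorem, Dehn's lemma, basic simple homotopy theory [M], and the following results.

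* **Isolating blocks** [CE]. Every neighbourhood of an isolated invariant set $S$ contains a compact smooth domain $K$ that isolates $S$ and has only external tangencies. That is, an orbit tangent to $\partial K$ lies outside $K$ for small nonzero times.
* **The s-cobordism theorem** of Barden, Mazur and Stallings (see [M]). A compact smooth s-cobordism of dimension at least 6, with a product structure on its side boundary, has a product structure extending the given one.
* **The stable s-cobordism theorem** [Q]. In dimension 5 the same holds after connected sum with finitely many copies of $(S^2\times S^2)\times I$ along arcs joining the two ends.

Our moves on blocks are modelled on Gabai's product decompositions of sutured manifolds [G]. The colourings were suggested by Kuperberg's Hopf algebra invariants of Heegaard diagrams [Ku]. Step 2 of the proof of Theorem D is the classical uniqueness argument for thickenings [W].

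## 2. Continuation classes are classes of blocks

Let $I=[0,1]$. A *block* is a compact $n$-dimensional submanifold $N\subset M$ with corners such that
$$\partial N=N^+\cup(\Gamma\times I)\cup N^-,\qquad \partial N^+=\Gamma\times0,\quad \partial N^-=\Gamma\times 1,\quad N^+\cap N^-=\varnothing .$$
Any of these pieces may be empty. We call $\Gamma\times I$ the *side* and its segments $\{x\}\times I$ *vertical*. The parametrization of these segments is immaterial. The *exterior* is $Z=\operatorname{cl}(M\setminus N)$.

Rounding corners turns a block into a smooth domain with a marked codimension-zero submanifold $N^-$ of its boundary. The side becomes a collar of $\partial N^-$. These data determine the block up to ambient isotopy, and we pass freely between the two descriptions. In particular, the side can be made arbitrarily thin.

A vector field is *adapted* to $N$ if it points transversally inward on $N^+$, points transversally outward on $N^-$, and is a positive multiple of $\partial_t$ on the side. Every boundary point then leaves $N$ in forward or backward time. So $S=\operatorname{Inv}N$ is isolated, and we call $N$ a *block for* $S$.

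Blocks $N'\subset N$ differ by a *product move* if
$$N=N'\cup(R\times I),\qquad N^+=N'^+\cup (R\times0),\qquad N^-=N'^-\cup(R\times1).$$
Here $R$ is a compact $(n-1)$-manifold with $\partial R=\Gamma\sqcup\Gamma'$, and $N'\cap(R\times I)=\Gamma'\times I$. Blocks are *equivalent* if they are connected by ambient isotopies and product moves in either direction.

**Proposition 1.** *Every isolated invariant set has a block. Assigning a block to a set gives a bijection between continuation classes and equivalence classes of blocks.*

*Proof. Existence.* Take $K$ as in [CE]. Let $t^+,t^-:K\to[0,\infty]$ be the backward and forward exit times. They are continuous. At interior points they are smooth where finite, because the exit is then transverse. Along orbits, $t^+$ increases and $t^-$ decreases at unit speed. Let $T>0$, and let $c>2T$ be a regular value of $t^++t^-$. Then
$$L=\{t^+\ge T,\ t^-\ge T,\ t^++t^-\ge c\}$$
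is a block for $S$.

*Uniqueness.* Given two blocks for $S$, choose $K$ in the interior of both. We show that each of them, say $N$, is equivalent to $L$ for large $T$.

Take $T$ so large that every point whose orbit stays in $N$ for time $T$ in both directions lies in $K$. An orbit segment in $N$ with endpoints in $L$ then lies in $K$, and hence in $L$. Also, every half-orbit contained in $N$ accumulates on $S\subset\operatorname{int}L$. Therefore an orbit leaving $L$ in either time direction leaves $N$ without first returning to $L$.

Let $\bar L$ be the union of the maximal orbit segments in $N$ that meet $L$. It is $L$ with collars added along $L^\pm$, so it is a block isotopic to $L$. Every other maximal segment is finite and runs from $N^+$ to $N^-$. So $N$ and $\bar L$ differ by a product move.

*Continuation implies equivalence.* Let $N$ be a block for the slice $S_{\lambda_0}$ of a continuation. Extend the hypersurface $N^-$ slightly. For $\lambda$ near $\lambda_0$, follow the $X_\lambda$-orbits from $\partial N^+$ to this hypersurface. They form the side of a block $N_\lambda$ close to $N$, and hence isotopic to it. By upper semicontinuity of maximal invariant sets, $N_\lambda$ isolates $S_\lambda$. So the class of the block is locally constant in $\lambda$.

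*Equivalence implies continuation.* The fields adapted to a given block form a nonempty convex set, so a block determines one continuation class. An ambient isotopy transports a field through a continuation. For a product move, choose a field adapted to both blocks that equals $\partial_t$ on $R\times I$. Then $\operatorname{Inv}N=\operatorname{Inv}N'$. ∎

In a product move, $R\times I$ collapses onto $(\Gamma'\times I)\cup(R\times1)$. It follows that $H_*(N,N^-;\mathbb Z\pi)$, the torsion $\tau(S)$, and the pointed simple homotopy type of $N/N^-$ are continuation invariants.

**Lemma 2.** *If $N$ is a block for $S\subset \mathbb R^n$, then $N\times D^k$, with exit set $N^-\times D^k$, represents the continuation class of $S^{(k)}$.*

*Proof.* Stabilization respects continuation, so we may perturb $X$ slightly to point inward along the side. Then $(X,-y)$ is transverse to all faces of $N\times D^k$, and points outward exactly on $N^-\times D^k$. Round the corners between the inward faces. Near the remaining corner, remove the orbit segments of duration less than a small constant. The result is the required block. ∎

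## 3. Colourings

A *triangular group* is a group $G$ with subgroups $A,E,B$ such that $E$ normalizes $A$ and $B$, and multiplication $A\times E\times B\to G$ is bijective. In particular,
$$AE\cap EB=E.$$
The following are subgroups of $G\times E$:
$$K^-=\{(ae,e)\},\qquad K^+=\{(eb,e)\},\qquad K^0=K^-\cap K^+=\{(e,e)\}.$$

A *cocycle* on a space is a homomorphism from its fundamental groupoid to a group. So it is a multiplicative function on paths that is invariant under homotopy with fixed endpoints. An arbitrary group-valued function $u$ on the space acts on cocycles by
$$\rho^u(\gamma)=u(\gamma(0))^{-1}\rho(\gamma)\,u(\gamma(1)).$$
By van Kampen's theorem, cocycles on two subpolyhedra that agree on their intersection glue uniquely.

**Definition.** A *colouring* of a block $N$ by a triangular group consists of a $G$-valued cocycle $\rho$ on $N$ and an $E$-valued cocycle $\epsilon$ on $Z$ such that $(\rho,\epsilon)$ takes values

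* in $K^-$ on paths in $N^-$,
* in $K^+$ on paths in $N^+$,
* in $K^0$ on paths in the side.

A *gauge change* is a pair of functions $u:N\to G$ and $v:Z\to E$ satisfying the same three conditions pointwise. A colouring is *trivial* if some gauge change makes $\rho$ take values in $E$.

If $\rho$ is $E$-valued, then $\rho$ and $\epsilon$ agree on $\partial N$ and glue to a cocycle on $M$. Hence:

$(*)$ *In a trivial colouring, $\epsilon(\gamma)=1$ for every loop $\gamma$ in $Z$ that is null-homotopic in $M$.*

When $A=E=1$, colourings are flat bundles on the forward index. When $E=B=1$, they are flat bundles on the backward index. General triangular groups couple the two time directions to each other and to the exterior.

**Proposition 3.** *A product move induces a bijection on gauge classes of colourings. The bijection and its inverse preserve triviality.*

*Proof.* Write $N=N'\cup T$ and $Z'=Z\cup T$, where $T=R\times I$. Call a colouring of $N$ *special* if $\rho$ is $E$-valued on paths in $T$. In that case $\rho=\epsilon$ on $T\cap Z$, and
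$$(\rho',\epsilon')=(\rho|_{N'},\ \epsilon\cup\rho|_T)$$
is a colouring of $N'$. This construction has the inverse $(\rho,\epsilon)=(\rho'\cup\epsilon'|_T,\ \epsilon'|_Z)$. In the same way, gauge changes on $N$ with $u(T)\subset E$ correspond to gauge changes on $N'$. Moreover $\rho$ is $E$-valued exactly when $\rho'$ is. So it remains to prove two claims. For $x\in R$, let $\gamma_x$ be the vertical path from $(x,1)$ to $(x,0)$.

*Every colouring is gauge equivalent to a special one.* Write $\rho(\gamma_x)=a_xe_xb_x$. For $x\in\Gamma$ we have $a_x=b_x=1$. Set $v=1$, and set $u=1$ off $T$ and on $\Gamma\times I$. For $x\in R\setminus\Gamma$ put
$$u(x,1)=a_x,\qquad u(x,0)=b_x^{-1}.$$
For $0<t<1$, choose $u(x,t)$ so that $\rho^u$ equals $1$ on the segment from $(x,1)$ to $(x,t)$.

After this gauge change, all vertical paths in $T$ have values in $E$. A path in $R\times1$ has value in $AE$. It is homotopic to a path in $R\times0$ preceded and followed by vertical paths, so its value also lies in $EB$. Hence its value lies in $E$. These paths and the vertical ones generate the fundamental groupoid of $T$.

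*A gauge change between special colourings has $u(T)\subset E$.* Both colourings are $E$-valued on $\gamma_x$, and $u(x,0)\in EB$. So $u(x,1)\in AE\cap EB=E$. Applying $E$-valuedness to the subpaths of $\gamma_x$ gives $u(x,t)\in E$ for all $t$. ∎

Condition (3) of Theorem A means that every colouring of a block for $S$, by every triangular group, is trivial. By Propositions 1 and 3 this condition is invariant under continuation, and it holds for the empty block. **So conditions (1)–(3) are necessary in every manifold and every dimension.**

Call a block *fully connected* if $\Gamma$, $N^+$, $N^-$, $N$ and $Z$ are all nonempty and connected. We then use one vertical segment as a common base point.

**Lemma 4.** *On a fully connected block, any homomorphisms $\rho:\pi_1N\to G$ and $\epsilon:\pi_1Z\to E$ with $(\rho,\epsilon)(\pi_1N^\pm)\subset K^\pm$ extend to a colouring. A colouring is trivial if and only if $\rho(\pi_1N)\subset E$.*

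*Proof.* For each point $y$, choose a path $c_y$ from a point of the base segment to $y$. Take it in the side if $y$ is in the side, in the union of the side and $N^\pm$ if $y\in N^\pm$, and otherwise in whichever of $N$ and $Z$ contains $y$. Closing up paths by means of the $c_y$ extends the homomorphisms to a colouring.

Given any colouring, $u(y)=\rho(c_y)^{-1}$ and $v(y)=\epsilon(c_y)^{-1}$ define a gauge change. After it, all values of $\rho$ lie in $\rho(\pi_1N)$. This proves "if". Conversely, any gauge change conjugates $\rho(\pi_1N)$ by an element of $E$. ∎

## 4. Proof of Theorem B

### A colouring of an arbitrary block

For any group $H$, put
$$G=H^3,\quad A=\{(a,a,1)\},\quad E=\{(e,e,e)\}\cong H,\quad B=\{(1,b,b)\}.$$
The equation $(x,y,z)=(ae,aeb,eb)$ has the unique solution $a=yz^{-1}$, $e=zy^{-1}x$, $b=x^{-1}y$. So $G$ is triangular.

Given a block, form a space $Y$ from $Z$ and three copies $N_1,N_2,N_3$ of $N$. Identify all four copies of the side, and identify
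$$N^+\ (\text{in }Z)=N_1^+,\qquad N_1^-=N_2^-,\qquad N_2^+=N_3^+,\qquad N_3^-=N^-\ (\text{in }Z).$$
Then $Y$ is homotopy equivalent to the manifold obtained from $M$ by replacing the cobordism $N$ with the composite $N\bar NN$, where $\bar N$ is $N$ reflected. Indeed, collapsing the vertical segments of the side gives the same space in both cases.

Let $H=\pi_1Y$, and take an $H$-valued cocycle on $Y$ that is the identity on based loops. Restrict it to get $\epsilon$ on $Z$ and $\rho_i$ on $N_i$. On $N^-$ we have $\rho_1=\rho_2$ and $\rho_3=\epsilon$. On $N^+$ we have $\rho_1=\epsilon$ and $\rho_2=\rho_3$. On the side all four agree. So $\rho=(\rho_1,\rho_2,\rho_3)$ and $\epsilon$ form a colouring.

### The example in dimension three

Take a ball $D^2\times I\subset S^3$, drawn with $I$ running from left to right. Place in it the two-strand tangle $\mathcal T$ whose diagram is a vertical column of three half-twists. Its NW and SW endpoints lie on $D^2\times0$, and its NE and SE endpoints lie on $D^2\times1$. Since three is odd, each strand joins the left face to the right face. Outside the ball, join NW to NE and SW to SE without crossings. This gives an unknot $J$, whose exterior $V$ is a solid torus.

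Let $N=V\cap(D^2\times I)$. This is a block. Its faces $N^\pm$ are discs with two holes, and its side consists of three annuli. Filling in the two tubes is, up to isotopy, a product move from $N$ to $D^2\times I$. Hence $N/N^-$ and $N/N^+$ are contractible.

Now re-embed $V$ in $\mathbb R^3\subset S^3$ as a tubular neighbourhood of a trefoil, and let $C$ be the trefoil exterior. This re-embeds $N$ without changing either index. Up to homotopy, the associated space is
$$Y=C\cup_{\partial V}V',$$
where $V'$ is the exterior of the knot obtained from $J$ by replacing $\mathcal T$ with $\mathcal T\bar{\mathcal T}\mathcal T$. That knot is the pretzel knot $P(3,-3,3)$. It has determinant $9$, so it is nontrivial.

By Dehn's lemma, the common boundary torus is $\pi_1$-injective in both $C$ and $V'$. Thus $\pi_1C$ injects into the amalgamated product $H=\pi_1Y$. In the colouring above, a meridian $\mu\subset\mathbb R^3$ of the trefoil therefore has $\epsilon(\mu)\ne1$.

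### Arbitrary manifolds

Let $F$ be a point if $n=3$, and let $F=S^{n-3}$ otherwise. Embed $\mathbb R^3\times F$ as an open subset of a coordinate ball in $M$, and consider the block $N\times F$. Its two indices $(N/N^\pm)\wedge F_+$ are contractible. It lies in a ball, so its relative $\mathbb Z\pi$-chain complex is induced from an acyclic complex over $\mathbb Z$. Hence (1) and (2) hold.

The projection $\mathbb R^3\times F\to\mathbb R^3$ extends to a continuous map $M\to S^3$ that sends all other points to $\infty$. Pull back the colouring along this map. The loop $\mu\times\{\mathrm{pt}\}$ is null-homotopic in $M$ and has $\epsilon\neq1$. By $(*)$, the colouring is nontrivial. So the invariant set of any adapted field does not continue to the empty set.

On $\mathbb R^n$, a sufficiently close polynomial approximation on the block lies in the same continuation class. ∎

The same block in its unknotted embedding is equivalent to the empty block. So no invariant of the germ of the flow along $S$ can decide whether $S$ continues to the empty set.

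## 5. Simplifying fundamental groups by continuation

### Two operations

**Attaching a $k$-handle** ($k=1,2$ and $2k<n$). Let $D^k\subset Z$ be a neatly embedded disc with boundary in $\Gamma\times\{1/2\}$. The normal field $\partial_t$ along its boundary extends to a nowhere zero normal field on the disc, since $\pi_{k-1}(S^{n-k-1})=0$. After the side is made thin, the disc has a tubular neighbourhood $(D^k\times D^{n-1-k})\times I$ that meets $N$ in vertical segments.

Add this neighbourhood to $N$. This attaches a $k$-handle to each of $N$ and $N^\pm$, performs surgery on $\Gamma$, and removes a $k$-disc from $Z$.

**Drilling an arc or a band** ($k=0,1$). Let $D^k\times I\subset N$ be neatly embedded, with $D^k\times0\subset N^+$, with $D^k\times1\subset N^-$, and with $\partial D^k\times I$ vertical in the side. Trivialize its normal bundle along $D^k\times0$, extend vertically along the side, and then extend over $D^k\times I$.

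Remove the resulting tubular neighbourhood from $N$. This removes a submanifold of codimension $n-1-k$ from each of $N$ and $N^\pm$, and attaches a $(k+1)$-handle to $Z$. For $k=0$ it adds a sphere to $\Gamma$. For $k=1$ it performs surgery on a pair of points of $\Gamma$.

Up to isotopy, each operation is a product move, in which $R$ is a collar of $\Gamma$ with one handle attached.

**Lemma 5.** *If $n\ge4$ and $H_j(N,N^\pm;\mathbb Z/2)=0$ for $j=0,1$, then $N$ is equivalent to a fully connected block.*

*Proof.* If $N$ is empty, replace it by a small product ball. Otherwise, by hypothesis, each component of $N$ contains exactly one component of $N^+$ and one of $N^-$. Drill one arc in each component. Each component then has connected boundary. A path in $M$ between points of $Z$ can be rerouted along these boundaries, so $Z$ is connected.

Attach 1-handles along arcs in $Z$ until $\Gamma$ is connected. The exterior stays connected, and every component of $N$ and of $N^\pm$ meets the side. ∎

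For the rest of this section, $M$ is as in Theorem A. Fix a vertical base segment, which all operations will avoid, and write
$$P=\pi_1N^-,\qquad Q=\pi_1N^+,\qquad G=\pi_1N,\qquad E=\pi_1Z.$$
Inclusions induce maps $j:P,Q\to G$ and $r:P,Q\to E$.

In each operation, each of $N$, $N^\pm$ and $Z$ either grows or loses a submanifold of codimension at least 3. The latter changes neither components nor fundamental groups. So each operation gives homomorphisms from the four old groups to the four new ones. These commute with $j$, with $r$, and with the maps to $\pi$.

Since $\dim\Gamma\ge3$, every loop in $\Gamma$ can be moved off the surgery spheres. It therefore persists as a loop in the new $\Gamma$.

### Reduced blocks

Call a fully connected block *reduced* if $\pi_1\Gamma\to E$ is onto and its kernel maps trivially to $P$ and to $Q$. For a reduced block, the maps out of $\pi_1\Gamma$ descend to homomorphisms
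$$i_P:E\to P,\qquad i_Q:E\to Q,\qquad\text{with}\quad ri_P=ri_Q=\mathrm{id},\quad ji_P=ji_Q .$$
Call an element of $P$, $Q$ or $G$ *exterior* if it lies in the image of $i_P$, $i_Q$ or $ji_P$, respectively.

Loops in $\Gamma$ persist, so a sequence of operations between reduced blocks commutes with $i_P$ and $i_Q$. In particular it takes exterior elements to exterior elements. We denote an element and its later images by the same letter.

**Lemma 6.** *A fully connected block can be made reduced by attaching 1-handles and 2-handles. The new $G$ is generated by the image of the old one and by exterior elements. If $\pi_1\Gamma\to E$ was already onto, the construction is surjective on all four groups.*

*Proof.* The hypothesis on $M$ makes $E$ finitely presented. If $\pi_1\Gamma\to E$ is not onto, make it onto by attaching 1-handles along arcs that represent generators of $E$. This does not change $E$, and the new generators of $G$ are represented by loops in $\Gamma$.

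The kernel of $\pi_1\Gamma\to E$ is now normally generated by finitely many elements. Represent them by disjoint embedded circles in $\Gamma$. Since $n\ge5$, these bound disjoint embedded discs in $Z$. Attach the corresponding 2-handles. This is surjective on all four groups.

The trace $R$ of these surgeries has $\pi_1R\cong E$. It is obtained from its new end $\Gamma'$ by attaching handles of index $n-3\ge2$. So $\Gamma'$ is connected and $\pi_1\Gamma'\to\pi_1R$ is onto. The maps from $\pi_1\Gamma'$ to the new $P$, $Q$ and $E$ all factor through $\pi_1R$. Hence the new block is reduced. ∎

**Lemma 7.** *From a reduced block one can pass to an equivalent reduced block, with groups $P',Q',G',E'$, by either of the following moves.*

**(α)** *Given $g\in G$, arrange that $g=j(p)j(q)$ for some $p\in P'$ and $q\in Q'$. The group $G'$ is generated by the image of $G$, the exterior elements, and $j(p)$.*

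**(β)** *Given $p\in P$ and $q\in Q$ with $j(p)=j(q)$, arrange that $p=i_P(e)$ and $q=i_Q(e)$ for a single $e\in E'$. All four homomorphisms from old to new groups are surjective.*

*Proof.* (α) Choose an embedded arc from $N^-$ to $N^+$ that has endpoints near the base segment and represents $g$. Drill it. This adds a sphere to $\Gamma$, and we choose a point $z$ on that sphere. Let $\sigma^-$ and $\sigma^+$ be the short paths in the two faces from the base segment to $(z,1)$ and $(z,0)$.

Attach a 1-handle joining the old $\Gamma$ to the sphere. The block is again fully connected. Let $w$ be a path in the new $\Gamma$ from the base point to $z$ that runs once over the handle. Put
$$p=\sigma^-\cdot(w\times1)^{-1},\qquad q=(w\times0)\cdot(\sigma^+)^{-1}.$$
The rectangle $w\times I$ shows that $j(p)j(q)=g$. The handle adds one free generator to $G$, which we may take to be $j(p)$. Now apply Lemma 6.

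(β) Choose $x,y\in\Gamma$ near the base point. Represent $p$ by an embedded arc in $N^-$ from $(x,1)$ to $(y,1)$. Represent $q$ by an embedded arc in $N^+$ from $(x,0)$ to $(y,0)$. Together with the two vertical segments, these arcs form a circle that is null-homotopic in $N$. Since $n\ge5$, the circle bounds an embedded band. Drill this band.

The groups $P,Q,G$ are unchanged and $E$ is replaced by a quotient, so $\pi_1\Gamma\to E$ is still onto. The new $\Gamma$ is connected. It contains a loop $c$ running along the band such that $c\times1$ represents $p$ and $c\times0$ represents $q$. Apply Lemma 6, and let $e$ be the class of $c$. ∎

### The main step

**Proposition 8.** *Suppose every colouring of a fully connected block is trivial. Then the block is equivalent to a fully connected block for which the maps $\pi_1N^\pm\to\pi_1N\to\pi_1M$ are all isomorphisms.*

*Proof.* We first perform infinitely many moves to construct one triangular group. Triviality of the resulting colouring then lets us finish in finitely many moves.

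**Step 1: a triangular limit.** Start from a reduced block $N_0$. All groups involved are countable. By diagonal enumeration there is a sequence of moves
$$N_0\to N_1\to N_2\to\cdots$$
with two properties. Every element of every $G_k$ is eventually subjected to (α). Every pair in $P_k\times Q_k$ with equal images in $G_k$ is eventually subjected to (β). The direct limits inherit the maps $i_P,i_Q,j,r$, and they satisfy:

* (a) $G_\infty=j(P_\infty)\,j(Q_\infty)$.
* (b) If $j(p)=j(q)$, then $p=i_P(e)$ and $q=i_Q(e)$ for some $e\in E_\infty$.

Take $q=1$ in (b). Then $e=r(q)=1$, so $j$ is injective on $P_\infty$. The same holds on $Q_\infty$. Regard these groups and $E_\infty$ as subgroups of $G_\infty$. By (b), $P_\infty\cap Q_\infty=E_\infty$.

Let $A$ and $B$ be the kernels of the retractions $r$ on $P_\infty$ and $Q_\infty$. They are normalized by $E_\infty$, and (a) gives $G_\infty=AE_\infty B$. If $aeb=a'e'b'$, then $b'b^{-1}\in P_\infty\cap B=1$, and it follows that $a=a'$ and $e=e'$. So $G_\infty$ is triangular.

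By Lemma 4, the maps $G_0\to G_\infty$ and $E_0\to E_\infty$ define a colouring of $N_0$. It is trivial by hypothesis, so $G_0$ maps into $E_\infty$. Since $G_0$ is finitely generated, there is an $m$ such that all elements of $G_0$ are exterior in $G_m$.

**Step 2: removing the new generators.** We claim that for each $k\le m$, finitely many (β)-moves starting from $N_m$ make all elements of $G_k$ exterior. Step 1 is the case $k=0$.

Suppose this has been achieved for some $k<m$. If $N_k\to N_{k+1}$ is a (β)-move, then $G_k\to G_{k+1}$ is onto and there is nothing to do.

Otherwise it is an (α)-move with $g=j(p)j(q)$, and it suffices to make $p$ exterior. In the current block $g$ is exterior, say $g=ji_Q(e)$. Thus
$$j(p)=j\big(i_Q(e)\,q^{-1}\big),$$
and one (β)-move makes $p$ exterior. This proves the claim.

Take $k=m$. Because (β)-moves are surjective, we obtain a reduced block in which all of $G$ is exterior.

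**Step 3: the faces.** Each of finitely many generators $p$ of $P$ now satisfies $j(p)=ji_Q(e)$ for some $e$. A (β)-move makes it exterior. Treat the generators of $Q$ in the same way. By surjectivity, we reach a reduced block in which $i_P$ and $i_Q$ are isomorphisms and $E\to G$ is onto.

By van Kampen's theorem, $\pi_1\partial N$ is the pushout of $P\leftarrow\pi_1\Gamma\to Q$. Hence it maps isomorphically to $E=\pi_1Z$. Applying van Kampen's theorem to $M=N\cup Z$ now gives $G\cong\pi$.

The kernel of the surjection $E\to\pi$ is normally generated by finitely many elements. For each such element $e$, apply (β) to the pair $(i_P(e),1)$. This kills $e$. The moves are surjective and commute with the maps to $\pi$, so afterwards $E\to\pi$ is an isomorphism. The maps from $E$ to $P$, $Q$ and $G$ are still onto. So all four groups map isomorphically to $\pi$. ∎

## 6. Proofs of Theorems A and C

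*Proof of Theorem A.* Necessity was proved in Section 3. Assume (1)–(3).

By (1), the relative $\mathbb Z\pi$-chain complex is contractible, so $H_*(N,N^-;\mathbb Z/2)=0$. Lefschetz duality gives the same for $N^+$. By Lemma 5 and Proposition 8, we may assume that $N$ is fully connected and that $\pi_1N^\pm\cong\pi_1N\cong\pi$.

By (1) and (2), the inclusion $N^-\subset N$ is now a simple homotopy equivalence. By duality, $N^+\subset N$ is also a homotopy equivalence. Thus $N$ is an s-cobordism with a product structure on its side. If $n\ge6$, it is a product, and one product move turns it into the empty block.

Let $n=5$. Choose an outer collar $\Gamma\times[0,1]\times I$ of the side. Since $S^2\times S^2$ embeds in $\mathbb R^5$, we can take the ambient connected sum of the hypersurface $\Gamma\times[0,1]\times\{1/2\}$ with any number $s$ of small copies of $S^2\times S^2$. This gives a two-sided hypersurface
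$$R\cong(\Gamma\times[0,1])\,\#\,s(S^2\times S^2)$$
in $Z$. Attaching a thin product $R\times I$ is a product move.

Abstractly, this move takes the connected sum of $N$ with $s$ copies of $(S^2\times S^2)\times I$ along arcs. The choice of arcs is immaterial: since $\pi_1N^\pm\to\pi_1N$ is onto, all arcs joining the two faces are homotopic, and hence isotopic. By [Q], the new block is a product for some $s$.

In both cases $S$ continues to the empty set, by Proposition 1. ∎

**Corollary 9.** *Let $M$ be as in Theorem A and simply connected, with $n\ge6$. Let $2\le k\le n-2$. Then $S$ continues to a hyperbolic equilibrium with $k$-dimensional unstable manifold if and only if $H_*(N,N^-;\mathbb Z)\cong\tilde H_*(S^k)$ and every colouring of $S$ is trivial.*

*Proof.* Such an equilibrium has a fully connected block that is a ball. Its colourings are trivial by Lemma 4.

Conversely, duality, Lemma 5 and Proposition 8 let us make $N$ and $N^\pm$ simply connected. By Smale's handle cancellation [S], such a cobordism of dimension at least 6 with this homology has a Morse function with exactly one critical point, of index $k$. Its negative gradient can be chosen adapted to $N$. ∎

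*Proof of Theorem C.* If $S^{(k)}$ continues to the empty set, then $h(S)=h(S^{(k)})$ is trivial.

For the converse, replace $S$ by $S^{(k-1)}$, so that $k=1$ and $n\ge4$. By duality and Lemma 5, we may assume that $N$ is fully connected. By Lemma 2, $S^{(1)}$ is represented by $\hat N=N\times[-1,1]$, with exit face $N^-\times[-1,1]$. This block is also fully connected, and it has two further properties.

* The map $\pi_1\hat N^+\to\pi_1\hat N$ is onto, because up to a collar $\hat N^+$ contains $N\times\{1\}$.
* The exterior is simply connected. Its parts with $y\ge0$ and $y\le0$ are contractible, and they meet in the connected set $Z$.

So in any colouring, $\epsilon$ is trivial on loops. It follows that $\rho(\pi_1\hat N)\subset B$, and then that $\rho(\pi_1\hat N^-)\subset A\cap B=1$. Since $N/N^-$ is simply connected, $\pi_1\hat N^-$ normally generates $\pi_1\hat N$. Thus $\rho(\pi_1\hat N)=1$, and the colouring is trivial by Lemma 4.

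Condition (1) holds because $h(S)$ is trivial. Condition (2) holds because $\operatorname{Wh}(1)=0$. Theorem A completes the proof. ∎

## 7. Proof of Theorem D

The simple homotopy type of the index is a continuation invariant by Section 2. By Lemma 2 it is unchanged by stabilization. This proves necessity.

**Step 1: after one stabilization, the exit face can be made a disc.** Let $N\subset\mathbb R^n$ be a block. Choose a smooth function $u:\mathbb R^n\to\mathbb R$ that is positive on $N\setminus N^-$ and vanishes with nonzero differential on $N^-$. The graph
$$\Lambda=\{(x,y):y+u(x)=0\}\cong\mathbb R^n$$
meets $N\times0$ transversally, exactly in $N^-\times0$.

Thicken $N\times0$ slightly along a transverse vector field that is tangent to $\Lambda$ near $N^-\times0$. The result $\hat N$ is isotopic to $N\times D^1$. It lies on one side of $\Lambda$ and meets $\Lambda$ exactly in its exit face.

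Choose a disc $\Delta\subset\Lambda$ that contains this face in its interior. Let $\Delta\times I$ be a collar on the other side of $\Lambda$. After adjusting corners,
$$W=\hat N\cup(\Delta\times I),\qquad W^-=\Delta\times1$$
is a block. It arises from $\hat N$ by adding a collar to the exit face and then making the product move with $R=\operatorname{cl}(\Delta\setminus\hat N^-)$. So $W$ represents $S^{(1)}$. Since $W^-$ is a disc, $W$ with a base point in $W^-$ has the pointed simple homotopy type of $N/N^-$.

**Step 2: uniqueness.** Construct $W_0,W_1\subset\mathbb R^m$ in this way, where $m=n+1$. Put $d=n+k$, so that $d\ge2m+2\ge6$. By Lemma 2, the block $B_i=W_i\times D^{d-m}$ represents $S_i^{(k)}$, and its exit face is a disc.

By hypothesis there is a simple homotopy equivalence $W_0\to\operatorname{int}B_1$ that matches the base components. Since $d\ge2m+2$, it is homotopic to an embedding, and this embedding is isotopic in $\mathbb R^d$ to the inclusion of $W_0\times0$. Extend the isotopy and shrink the factor $D^{d-m}$. We may then assume that $B_0\subset\operatorname{int}B_1$ and that this inclusion is a simple homotopy equivalence.

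Let $U=\operatorname{cl}(B_1\setminus B_0)$. Since $d-m\ge3$, the inclusions $\partial B_i\subset B_i$ and $U\subset B_1$ induce bijections on components and isomorphisms on fundamental groups. By excision in universal covers, $\partial B_0\subset U$ is a simple homotopy equivalence. So each component of $U$ is an s-cobordism, and hence a product.

Thus an ambient isotopy carries $B_0$ onto $B_1$ and matches the base components. The two exit discs then lie in the same connected boundary, so a further isotopy matches them as well. The blocks are equivalent, and Proposition 1 completes the proof. ∎

Every finite pointed complex occurs as an index up to simple homotopy: take a regular neighbourhood in Euclidean space, with a boundary disc as exit face. So **stable continuation classes correspond bijectively to simple homotopy types of finite pointed complexes.**

In particular, the homotopy index is a complete stable invariant whenever the Whitehead groups of its components vanish, for instance when it is simply connected. It is not complete in general. The lens spaces $L(7,1)$ and $L(7,2)$ are homotopy equivalent but not simple homotopy equivalent [M]. As normally attracting invariant manifolds they have the same Conley index, and no stabilization makes them related by continuation.
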